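\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{conjB}{Conjecture B}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\frg}{\mathfrak g}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frsl}{\mathfrak{sl}}
\newcommand{\calL}{\mathcal L}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\quad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gen}{gen}

\begin{document}

\title[Groups of type $E_8$ with the same maximal tori]
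{Adams operations on torsors and groups of type $E_8$ with the same maximal tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11E72; Secondary 17B25, 20G15, 20G41}
\keywords{Genus, maximal torus, torsor, Jordan grading, Rost invariant}

\begin{abstract}
Power operations are constructed on the torsors of every quasi-split simple
group in characteristic $0$. The Jordan grading of $E_8$ shows that they yield
nonisomorphic groups of type $E_8$ over $\bQ(x)$ with the same maximal tori,
which disproves a conjecture of Chernousov, Rapinchuk and Rapinchuk.
\end{abstract}

\maketitle

\section{Introduction}

In a series of papers, surveyed in \cite{RR20}, Prasad, Chernousov,
A.~Rapinchuk and I.~Rapinchuk have studied how far a simple algebraic group is
determined by its maximal tori. Here all fields have characteristic $0$, and
\emph{simple} means absolutely almost simple. Two groups over a field $K$
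\emph{have the same maximal tori} if every maximal $K$-torus of either one is
$K$-isomorphic to a maximal torus of the other. The \emph{genus} $\gen_K(G)$ is
the set of isomorphism classes of inner $K$-forms of $G$ with the same maximal
tori as $G$.

The results closest to this paper are the following:
\begin{enumerate}
\item Over a number field the genus of a simply connected simple group is
finite. It has one element unless the type is $A_n$ ($n>1$), $D_{2n+1}$ or
$E_6$. (See \cite{PR,RR20}.)

\item Over $k(x)$, with $k$ a number field, the genus has one element for the
groups of type $A_1$ \cite{GS,RR10}, for those of type $G_2$ \cite{CRR19}, and
for those of type $F_4$ which split over a quadratic extension \cite{CRR24}.

\item If $G$ is simple over a finitely generated field $k$, then every member
of $\gen_{k(x)}(G_{k(x)})$ is of the form $H_{k(x)}$ with $H\in\gen_k(G)$
\cite{CRR24}.
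\end{enumerate}

The standard way to get two groups in one genus is to replace a division
algebra by a power of it in the Brauer group, and this needs a center of order
at least $3$. Chernousov, Rapinchuk and Rapinchuk have proposed the next two
conjectures (see \cite{RR20} for the first and \cite{CRR24} for the second).

\begin{conjA}
Let $k$ be a number field and $G$ a simply connected simple group over $k(x)$
whose center has order at most $2$. Then $\gen_{k(x)}(G)$ has one element.
\end{conjA}

\begin{conjB}
Let $G$ be a simple group over a finitely generated field $k$. There is a
number $d$, depending only on the type of $G$, such that every member of the
genus of $G$ over $k(x_1,\dots,x_d)$ comes from a $k$-group which has the same
maximal tori as $G$ over every extension of $k$.
\end{conjB}

The inner forms with this last property make up the \emph{motivic genus} of
$G$, a notion due to Merkurjev.

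\medskip

Recall that the complex groups $G_2$, $F_4$ and $E_8$ contain Jordan subgroups
$\bZ_p^3$, with $p=2$, $3$ and $5$ \cite{Alek}. Elduque \cite{Eld} determined
the corresponding grading of $E_8$ one automorphism at a time. The first
automorphism has fixed subalgebra $\frsl(V_1)\oplus\frsl(V_2)$, with
$\dim V_j=5$. The other two act on $V_j$ as a diagonal matrix and a cyclic
shift, which commute up to a scalar $\epsilon_j$, and
$\epsilon_1\epsilon_2^2=1$. The remaining choice of $\epsilon_1$ is removed by
replacing a generator with one of its powers, which leaves the grading as it is.

This last step does change the twisted forms, where
the scalar $\epsilon_1$ becomes a Brauer class. The first two generators lie in
a maximal torus, and the third normalizes it. Raising the first two to the power
$m$ has no effect on the twisted torus, but it is a change of basis of
determinant $m^2$. Table~\ref{ta:squares} indicates why $E_8$ is the group to
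look at.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Type & Jordan subgroup & Squares in $\bF_p^\times$\\ \hline
$G_2$ & $\bZ_2^3$ & $1$\\ \hline
$F_4$ & $\bZ_3^3$ & $1$\\ \hline
$E_8$ & $\bZ_5^3$ & $1,\,-1$\\ \hline
\end{tabular}
\medskip
\caption{Determinants of the power maps}\label{ta:squares}
\end{table}

The difficulty is to treat all the maximal tori at once. It will be shown that
the power map does not depend on the torus, and that it is defined for every
torsor. Write $G_P$ for the twist of a group $G$ by a $G$-torsor $P$.

\begin{maintheorem}\leavevmode
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item Let $G$ be a quasi-split simple group with Coxeter number $h$. There are
maps $\psi^m\colon H^1(K,G)\to H^1(K,G)$, for $m\in\bZ/2h\bZ$, which commute
with field extensions and satisfy $\psi^1=\mathrm{id}$ and
$\psi^m\psi^n=\psi^{mn}$. If $m$ is prime to $2h$, then $G_P$ and
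$G_{\psi^mP}$ have the same maximal tori over every extension of $K$.

\item For every number field $k$ there are two nonisomorphic groups of type
$E_8$ over $k(x)$ with the same maximal tori, over $k(x)$ and over each of its
extensions.

\item In type $E_8$, the $5$-primary component $r_5$ of the Rost invariant
satisfies $r_5(\psi^mP)=m^2r_5(P)$. Over any field, a group of type $E_8$ with
$r_5\ne0$ has at least two elements in its motivic genus.

\item Let $G$ be a simple group of dimension $d$ over a finitely generated field
$k$. The genus of $G$ over $k(x_1,\dots,x_d)$ consists of the groups obtained
by extension of scalars from the motivic genus of $G$.
\end{enumerate}
\end{maintheorem}

Groups of type $E_8$ are simply connected with trivial center. So part (ii)
disproves Conjecture~A for every number field, while part (iv) proves
Conjecture~B in characteristic $0$. The exact size of the genus in (ii) is not
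determined here, and the general finiteness conjecture for the genus is not
addressed.

\smallskip

Several ingredients are due to others. Reducing a torsor to a maximal torus by
means of a cross-section goes back to Steinberg \cite{Ste}. The group scheme of
regular centralizers is used as in Ng\^o \cite{Ngo}. The torsors attached to
the Jordan subgroup of $E_8$ appear in the study of the invariant modulo $5$
\cite{Che,Gar,GQ}, and they are loop torsors in the sense of \cite{GP}. Part
(iv) combines result (3) above with a specialization theorem of Florence
\cite{Flo}. To the best of our knowledge the operations $\psi^m$ are new. They
are named after the unstable Adams operations on classifying spaces of Sullivan
and Wilkerson, which also restrict to power maps on a maximal torus.

\smallskip

The operations are constructed in Section~\ref{se:Adams}. Parts (ii) and (iii)
are proved in Section~\ref{se:E8}, and part (iv) in Section~\ref{se:generic}.

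\section{Adams operations}\label{se:Adams}

Let $G$ be a quasi-split simple group over a field $k$, with Lie algebra $\frg$.
For a right $G$-torsor $P$ over $K\supseteq k$, the Lie algebra of $G_P$ is
$\frg_P=(P\times\frg)/G$, and the class of $(p,y)$ is written $p\cdot y$. For a
subgroup $T$ of $G_K$, let $i_*\colon H^1(K,T)\to H^1(K,G)$ be the induced map.

An element of $\frg$ is \emph{regular} if the dimension of its centralizer is
the rank of $G$. Fix a principal $\frsl_2$-triple $(e,h_0,f)$ defined over $k$,
and let $S=f+\frg^e$ be the Kostant section. Four known facts will be used. For
the first three see \cite{Kos}, \cite{Vel} and \cite[\S\S1.2, 2.1]{Ngo}.
\begin{enumerate}
\item[(F1)] The regular elements form an open set $\frg^{\rm reg}$ whose
complement has codimension at least $2$.
\item[(F2)] There is a $G$-invariant morphism $\pi\colon\frg\to S$ which is the
identity on $S$. The map $(g,s)\mapsto\Ad(g)s$ is smooth and surjective from
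$G\times S$ to $\frg^{\rm reg}$.
\item[(F3)] The centralizers $J_s$ of the points $s\in S$ form a smooth
commutative subgroup scheme $J$ of $G\times S$.
\item[(F4)] Over a field of characteristic $0$, every torsor on the affine line
under a connected reductive group comes from the ground field
(Raghunathan and Ramanathan \cite{RaRa}).
\end{enumerate}

Here is a more precise form of part (i) of the Main Theorem.

\begin{theorem}\label{th:Adams}
For all $m\in\bZ$ and $K\supseteq k$ there are maps
$\psi^m\colon H^1(K,G)\to H^1(K,G)$ with the following properties.
\begin{enumerate}
\item[(a)] They commute with field extensions.
\item[(b)] If $s\in S(K)$ is semisimple and $\xi\in H^1(K,J_s)$, then
$\psi^m(i_*\xi)=i_*(m\xi)$.
\item[(c)] $\psi^1=\mathrm{id}$, $\psi^m\psi^n=\psi^{mn}$ and
$\psi^{m+2h}=\psi^m$, and each $\psi^m$ fixes the trivial class.
\item[(d)] Every maximal torus of $G_P$ is isomorphic to a maximal torus of
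$G_{\psi^mP}$. If $m$ is prime to $2h$, the two groups have the same maximal
tori over every extension of $K$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a $G$-torsor $P$ over $K$.

\step{Step 1:} A family of torsors over the regular elements.

Let $U$ be the open set of regular elements of $\frg_P$. Since $\pi$ is
invariant, it induces a morphism $U\to S$, also denoted by $\pi$. Let $J_U$ be
the pullback of $J$ to $U$, and put
\[
\tau=\{(u,p)\in U\times P: p\cdot\pi(u)=u\}.
\]
The group scheme $J_U$ acts on $\tau$ through the right action on $P$. After a
point of $P$ has been chosen over $\bar K$, the projection $\tau\to U$ becomes
the smooth surjection in (F2). Two pairs $(g,s)$ and $(g',s')$ have the same
image under that surjection if and only if $s=s'$ and $g^{-1}g'\in J_s$. Hence
$\tau$ is a $J_U$-torsor over $U$.

As $J_U$ is commutative, the multiple $m\tau$ is defined in $H^1(U,J_U)$. Let
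$Q$ be the $G$-torsor over $U$ induced from $m\tau$ by the inclusion
$J_U\subset G\times U$. If $E$ is an extension of $K$ and $u\in U(E)$, then the
fiber $\tau_u$ is a $J_{\pi(u)}$-torsor contained in $P_E$, and
\begin{equation}\label{eq:fibers}
P_E=i_*\tau_u,\qquad Q_u=i_*(m\tau_u)\qquad\text{in }H^1(E,G).
\end{equation}

\step{Step 2:} The class of $Q_u$ does not depend on $u\in U(E)$.

The variety $\frg_P$ is an affine space, of dimension $d$ say. By (F1) the
complement $Z$ of $U$ has dimension at most $d-2$. Let $u,u'\in U(E)$. The lines
which pass through $u$ or $u'$ and meet $Z$ sweep out a set of dimension at most
$d-1$. Since $E$ is infinite, there is a point $u''\in U(E)$, different from $u$
and $u'$, outside this set. The lines $uu''$ and $u'u''$ are then contained in
$U_E$. By (F4) the torsor $Q$ is constant on each of them, so
$Q_u\cong Q_{u''}\cong Q_{u'}$.

Now $U(K)$ is not empty, and we define $\psi^mP=Q_u$ for any $u\in U(K)$. The
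construction of $Q$ commutes with field extensions, so (a) holds.

\step{Step 3:} The remaining properties.

\step{3.1 (b):} Let $s\in S(K)$ be semisimple, so that $T=J_s$ is a maximal
torus of $G_K$. Let $\xi$ be a $T$-torsor and $P=(\xi\times G)/T$. Because $T$
fixes $s$, the image of $\xi\times\{s\}$ in $\frg_P$ is a single point
$u\in U(K)$, and $\pi(u)=s$. The inclusion of $\xi$ in $P$ is a $T$-equivariant
map $\xi\to\tau_u$, hence an isomorphism. Thus (b) follows from
\eqref{eq:fibers}.

\step{3.2 (c):} For any $P$ we may take $u\in U(K)$ semisimple. Then
$s=\pi(u)$ is semisimple too, and $P=i_*\tau_u$. So every class has the form
considered in (b), and (c) follows once we know that $2h$ annihilates
$H^1(K,T)$ for every maximal torus $T$ of $G_K$.

Let $\Phi$ be the set of roots of $T$ over $\bar K$, and let $R$ be the torus
whose character group is the permutation Galois module $\bZ[\Phi]$. Then
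$H^1(K,R)=0$ by Hilbert's Theorem~90. The roots define a homomorphism $T\to R$,
and the coroots a homomorphism $R\to T$. Their composition acts on cocharacters
by
\[
y\longmapsto\sum_{\alpha\in\Phi}\langle\alpha,y\rangle\,\alpha^\vee .
\]
This map commutes with the Weyl group, so it is a scalar. Its trace is
$2|\Phi|=2h\dim T$, so the scalar is $2h$. Therefore multiplication by $2h$ on
$H^1(K,T)$ factors through $H^1(K,R)=0$.

\step{3.3 (d):} Let $T'$ be a maximal torus of $G_P$. Choose a regular
$K$-point $u$ of $\Lie T'$ and put $T=J_{\pi(u)}$. The centralizer $T'$ of $u$
is the twist of $T$ by $\tau_u$ under conjugation, and so $T'\cong T$, because
$T$ is commutative. For the same reason the twist of $G$ by $i_*(m\tau_u)$,
which is $G_{\psi^mP}$, contains a maximal torus isomorphic to $T$.

If $mn\equiv1\pmod{2h}$, then $\psi^n\psi^mP=P$ by (c), so the roles of the two
groups can be exchanged. By (a) the argument applies over every extension of
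$K$.
\end{proof}

\begin{remark}
For $G=PGL_n$ the operation $\psi^m$ multiplies the Brauer class by $m$. The
primary decomposition of central simple algebras thus has an analogue in every
type. Given a prime $\ell$, take $m$ congruent to $1$ modulo the $\ell$-part of
$2h$ and divisible by the rest of $2h$. Let $K_\ell$ be the fixed field of a
Sylow pro-$\ell$ subgroup of the absolute Galois group. The groups
$H^1(K_\ell,T)$ are $\ell$-primary. Hence the torsor $\psi^mP$, which is defined
over $K$, is isomorphic to $P$ over $K_\ell$ and is trivial over $K_{\ell'}$ for
all primes $\ell'\neq\ell$. For $F_4$ and $\ell=2$, compare the reduced model of
an Albert algebra \cite{PeR}.
\end{remark}

\section{The $\bZ_5^3$-grading and the genus of $E_8$}\label{se:E8}

In this section $G$ is the split group of type $E_8$ over $\bQ$. Since
$G=\Aut\frg=\Aut G$, the set $H^1(K,G)$ classifies both the Lie algebras and the
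groups of type $E_8$ over $K$. Here $2h=60$, so Theorem~\ref{th:Adams}(d)
applies to $m=7$.

\begin{theorem}\label{th:E8}
Let $k$ be a field over which there is a cyclic division algebra of degree $5$.
Then there is a class $P\in H^1(k(x),G)$ with $\psi^7P\neq P$. The groups $G_P$
and $G_{\psi^7P}$ are not isomorphic, and they have the same maximal tori over
every extension of $k(x)$.
\end{theorem}

\begin{proof}
Only the first assertion has to be proved.

\step{Step 1:} Elduque's model of the Jordan subgroup, over $\bQ$.

Take the coefficient of the simple root with label $5$ and reduce it modulo $5$.
This gives a $\bZ_5$-grading of $\frg$ over $\bQ$, with components
\cite[\S2]{Eld}
\begin{equation}\label{eq:components}
\begin{gathered}
\frg_{\bar0}=\frsl(V_1)\oplus\frsl(V_2),\qquad
\frg_{\bar1}=V_1\otimes\ext^2V_2,\qquad
\frg_{\bar2}=\ext^2V_1\otimes\ext^4V_2,\\
\frg_{\bar3}=\ext^3V_1\otimes V_2,\qquad
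\frg_{\bar4}=\ext^4V_1\otimes\ext^3V_2,
\end{gathered}
\end{equation}
where $\dim V_1=\dim V_2=5$. There is a corresponding homomorphism
$SL(V_1)\times SL(V_2)\to G$, which we write
$(g_1,g_2)\mapsto\langle g_1,g_2\rangle$. For scalars
$\epsilon_1,\epsilon_2\in\mu_5$, the element
$\langle\epsilon_1,\epsilon_2\rangle$ acts on $\frg_{\bar\imath}$ as
$(\epsilon_1\epsilon_2^2)^i$.

Fix a Chevalley basis of $\frg$. Choose bases of $V_1$ and $V_2$ in which the
Chevalley generators of the two ideals of $\frg_{\bar0}$ are the usual matrix
units. The diagonal matrices then give a split maximal torus $T_0$ of $G$. The
Chevalley involution $\omega\in G(\bQ)$, with $\omega(e_\alpha)=-e_{-\alpha}$,
acts on both ideals as minus the transpose.

For $\zeta\in\mu_5$ let $\delta(\zeta)=\diag(1,\zeta,\dots,\zeta^4)$, and let
$c$ be the cyclic permutation matrix with
$\delta(\zeta)c=\zeta c\,\delta(\zeta)$. Put
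\[
\sigma_1(\zeta)=\langle\zeta^{-1},1\rangle,\qquad
\sigma_2(\zeta)=\langle\delta(\zeta),\delta(\zeta^2)\rangle,\qquad
\sigma_3=\langle c,c\rangle .
\]
The commutator of $\sigma_2(\zeta)$ and $\sigma_3$ is
$\langle\zeta,\zeta^2\rangle=1$. So we get a homomorphism
\[
\mu_5\times\mu_5\times\bZ/5\longrightarrow G
\]
defined over $\bQ$. Over $\bC$ its image is the Jordan subgroup. Note that
$\sigma_1$ and $\sigma_2$ take values in $T_0$, and that $\sigma_3$ normalizes
$T_0$. Also $\omega$ commutes with $\sigma_3$, because $c$ is an orthogonal
matrix.

Let $K$ be a field, $a,b\in K^\times$ and $\chi\in H^1(K,\bZ/5)$. We denote by
$P(a,b,\chi)\in H^1(K,G)$ the class of the cocycle
\begin{equation}\label{eq:cocycle}
\gamma\longmapsto
\sigma_1\Bigl(\frac{\gamma(a^{1/5})}{a^{1/5}}\Bigr)\,
\sigma_2\Bigl(\frac{\gamma(b^{1/5})}{b^{1/5}}\Bigr)\,
\sigma_3^{\chi(\gamma)} .
\end{equation}
It depends on $a$ and $b$ only modulo fifth powers.

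\step{Step 2:} The Adams operations act on these torsors by
\begin{equation}\label{eq:action}
\psi^mP(a,b,\chi)=P(a^m,b^m,\chi).
\end{equation}

The cocycle $\sigma_3^{\chi(\gamma)}$ lifts to $SL(V_1)\times SL(V_2)$, whose
first cohomology is trivial. So it equals $g^{-1}\gamma(g)$ for some
$g\in G(\bar K)$. The torus $T=gT_0g^{-1}$ is defined over $K$, and it splits
over an extension of degree dividing $5$. Since $\sigma_3$ commutes with
$\sigma_1$ and $\sigma_2$, the homomorphism
\[
j\colon\mu_5\times\mu_5\to T,\qquad
j(\zeta,\zeta')=g\,\sigma_1(\zeta)\sigma_2(\zeta')\,g^{-1},
\]
is defined over $K$. Multiplying \eqref{eq:cocycle} by $g$ on the left and by
$\gamma(g)^{-1}$ on the right shows that $P(a,b,\chi)=i_*j_*(a,b)$. The map
$j_*\colon(K^\times/K^{\times5})^2\to H^1(K,T)$ is a homomorphism. By
Theorem~\ref{th:Adams}(b), it is therefore enough to show that $T$ is
$G(K)$-conjugate to $J_s$ for some $s\in S(K)$.

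Take a regular $K$-point $y$ of $\Lie T$, and put $s=\pi(y)$ and
\[
X=\{g'\in G:\Ad(g')s=y\}.
\]
This is a torsor under the torus $J_s\cong T$, and we must show that it is
trivial. Its class is annihilated by $5$, by the degree of a splitting field of
$T$.

The class is annihilated by $2$ as well. To see this, note that
$n=g\omega g^{-1}$ lies in $G(K)$, because $\omega$ commutes with $\sigma_3$,
and that $\Ad(n)y=-y$. Let $n_0\in G(\bQ)$ be the automorphism which acts as
$(-1)^i$ on the eigenspace of $\ad h_0$ with eigenvalue $2i$. We have $i=-1$ on
$f$. The values of $i$ on $\frg^e$ are the exponents of $E_8$, which are all
odd. Hence $\Ad(n_0)s=-s$. As $s$ is regular semisimple and $-1$ belongs to the
Weyl group, $n_0$ normalizes $J_s$ and acts on it by inversion. The map
$\theta(g')=ng'n_0^{-1}$ is thus a $K$-automorphism of the variety $X$, and it
satisfies $\theta(g'z)=\theta(g')z^{-1}$ for $z\in J_s$. So the class of $X$
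equals its opposite. It follows that $X$ is trivial, and \eqref{eq:action} is
proved.

\step{Step 3:} Let $K=k(x)$, and choose $\chi\in H^1(k,\bZ/5)$ and
$b\in k^\times$ such that the cyclic algebra $D=(\chi,b)$ is a division algebra.
We normalize $(\chi,b)$ as the twist of the matrix algebra of degree $5$ by the
pair $(\delta,c)$. The Brauer class of $(\chi,b^m)$ is then $m[D]$. Put
\[
P=P(x,b,\chi),\qquad P'=\psi^7P=P(x^2,b^2,\chi).
\]
We show that the Lie algebras $\calL=\frg_P$ and $\calL'=\frg_{P'}$ are not
isomorphic.

\step{3.1 (the loop algebras):} Twisting $\frg$ by the last two factors of
\eqref{eq:cocycle} gives a $\bZ_5$-graded Lie algebra over $k$. Call it $\fra$
for the pair $(b,\chi)$, and $\fra'$ for the pair $(b^2,\chi)$. In $\fra$ the
twists of $\End V_1$ and $\End V_2$ are $(\chi,b)$ and $(\chi,b^2)$. In $\fra'$
they are $(\chi,b^2)$ and $(\chi,b^4)$. These are all division algebras, so
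$\fra_{\bar0}$ and $\fra'_{\bar0}$ are semisimple and contain no nonzero
nilpotent elements.

Let $t^5=x$. Since $\sigma_1(\zeta)$ acts as $\zeta^{-i}$ in degree
$\bar\imath$, the further twist by the first factor of \eqref{eq:cocycle} gives
\[
\calL=\bigoplus_{i=0}^4\fra_{\bar\imath}\otimes t^{i}K,\qquad
\calL'=\bigoplus_{i=0}^4\fra'_{\bar\imath}\otimes t^{2i}K,
\]
inside $\fra\otimes_kk(t)$ and $\fra'\otimes_kk(t)$. Let $\calL_q$ and
$\calL'_q$ be the sets of elements of order at least $q$ in $t$. Since
$2\cdot3\equiv1\pmod5$, we have
\begin{equation}\label{eq:quotients}
\calL_0/\calL_1=\fra_{\bar0},\quad \calL_1/\calL_2=\fra_{\bar1},\qquad
\calL'_0/\calL'_1=\fra'_{\bar0},\quad \calL'_1/\calL'_2=\fra'_{\bar3}.
\end{equation}

\step{3.2 (the filtrations are intrinsic):} No nonzero homogeneous element $v$
of $\fra$ is nilpotent. Otherwise the Jacobson--Morozov theorem gives
$w\in[v,\fra]$ with $[w,v]=2v$. Passing to its component of degree $\bar0$, we
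may assume $w\in\fra_{\bar0}$. By Morozov's lemma $w$ is the semisimple member
of an $\frsl_2$-triple, so $\ad w$ is diagonalizable with integer eigenvalues.
As $w\ne0$ and $\fra_{\bar0}$ has no center, some eigenvalue on $\fra_{\bar0}$
is nonzero. A corresponding eigenvector is a nonzero nilpotent element of
$\fra_{\bar0}$, a contradiction.

Extend the $t$-adic valuation to an algebraic closure of $k(t)$. Let
$0\neq y\in\calL$ have order exactly $q$ in $t$. Its leading coefficient is a
nonzero homogeneous element of $\fra$. So the matrix of $t^{-q}\ad y$ in a basis
of $\fra$ is integral, and its reduction is not nilpotent. Therefore $q$ is the
smallest valuation of an eigenvalue of $\ad y$. The same holds in $\calL'$.
Hence any $K$-isomorphism $\calL\to\calL'$ maps $\calL_q$ onto $\calL'_q$ for
all $q$.

\step{3.3 (the division algebra):} Suppose that there is such an isomorphism. By
\eqref{eq:quotients} it induces an isomorphism of $k$-Lie algebras
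$\fra_{\bar0}\to\fra'_{\bar0}$, together with a compatible isomorphism of
modules $\fra_{\bar1}\to\fra'_{\bar3}$.

By \eqref{eq:components}, on each of these modules exactly one of the two simple
ideals acts, over $\bar k$, with irreducible constituents of dimension $5$. The
other one acts with constituents of dimension $10$. So the isomorphism matches
the two distinguished ideals, and also the associative algebras of endomorphisms
which they generate. On $\fra_{\bar1}$, a form of $V_1\otimes\ext^2V_2$, this
algebra is the twist of $\End V_1$, namely $(\chi,b)$. On $\fra'_{\bar3}$, a
form of $\ext^3V_1\otimes V_2$, it is the twist of $\End V_2$, namely
$(\chi,b^4)$. Thus $[D]=4[D]$ in the Brauer group of $k$. This is impossible,
since $[D]$ has order $5$.
\end{proof}

\begin{remark}
Every number field $k$ satisfies the hypothesis. Take a cyclic extension of
degree $5$, a prime of $k$ which is inert in it, and an element $b$ of valuation
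$1$ at that prime. This proves part (ii) of the Main Theorem. For $k=\bQ$ one
may take $b=2$ and let $\chi$ define the real subfield of the eleventh
cyclotomic field. The two groups are then the automorphism groups of the
explicit algebras $\calL$ and $\calL'$ above.
\end{remark}

Part (iii) follows from the same computation. Let
$r\colon H^1(K,G)\to H^3(K,\bQ/\bZ(2))$ be the Rost invariant, and $r_5$ its
$5$-primary component.

\begin{theorem}
For every field $K$ and every $P\in H^1(K,G)$ one has
$r_5(\psi^mP)=m^2r_5(P)$. If $r_5(P)\neq0$, then $G_P$ and $G_{\psi^7P}$ are
distinct members of one motivic genus.
\end{theorem}

\begin{proof}
By Rost's theorem \cite{GMS}, the invariants of $G$ with values in
$H^3(-,\bQ/\bZ(2))$ which vanish on the trivial torsor form a cyclic group of
order $60$, generated by $r$. By Theorem~\ref{th:Adams}(a) and (c),
$r\circ\psi^m$ is such an invariant on the extensions of $\bQ$. Hence
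$r_5\circ\psi^m=c_mr_5$ for a constant $c_m\in\bZ/5$, which can be computed on
any one torsor with $r_5\ne0$.

Over extensions of $\bC$, the restriction of $r_5$ to the Jordan subgroup is a
nonzero multiple of the cup product \cite{Gar,GQ}:
\[
r_5\bigl(P(a,b,\chi)\bigr)=\lambda\,(a)\cup(b)\cup\chi,
\qquad\lambda\in(\bZ/5)^\times .
\]
Take $K=\bC(a,b,z)$, and let $\chi$ define $K(z^{1/5})$. The cup product is then
nonzero, and \eqref{eq:action} gives $c_m=m^2$. In particular
$r_5(\psi^7P)=-r_5(P)$ for all $P$, and Theorem~\ref{th:Adams}(d) completes the
proof.
\end{proof}

\section{Purely transcendental extensions}\label{se:generic}

It remains to prove part (iv). For a field $F$ let
$F'=\bigcup_nF((t^{1/n}))$ be the field of Puiseux series. The restriction map
from the absolute Galois group of $F'$ to that of $F$ is an isomorphism.
Moreover, the map $H^1(F,A)\to H^1(F',A)$ is bijective for every linear
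algebraic group $A$ over $F$ \cite{Flo}.

\begin{theorem}
Let $G$ be a simple group of dimension $d$ over a finitely generated field $k$,
and let $K=k(x_1,\dots,x_d)$. The members of $\gen_K(G_K)$ are exactly the
groups $H_K$ with $H$ in the motivic genus of $G$.
\end{theorem}

\begin{proof}
These groups belong to $\gen_K(G_K)$ by definition. Conversely, result (3) of
the Introduction, applied $d$ times, shows that any member of $\gen_K(G_K)$ is
$H_K$ for some $H\in\gen_k(G)$. Let $E$ be an extension of $k$ and $T$ a maximal
torus of $G_E$. We show that $T$ is isomorphic to a maximal torus of $H_E$. The
same argument applies with $G$ and $H$ exchanged.

\step{Step 1:} Deforming $T$ to the generic torus.

Let $\Omega$ be obtained from $E$ by passing to Puiseux series $d$ times, with
variables $t_1,\dots,t_d$. It contains the ring $R=E[[t_1,\dots,t_d]]$. Let
$v_1,\dots,v_d$ be a basis of $\Lie G$ over $k$, let $y$ be a regular $E$-point
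of $\Lie T$, and put $\tilde y=y+\sum_it_iv_i$. The centralizer of $\tilde y$ is
a torus over the complete local ring $R$ with special fiber $T$. It is therefore
isomorphic to $T_R$.

The coordinates of $\tilde y$ are algebraically independent over $k$. So they
define an embedding $K\to\Omega$ which sends $\sum_ix_iv_i$ to $\tilde y$. The
centralizer of $\sum_ix_iv_i$ is a maximal torus of $G_K$, and hence is
isomorphic to a maximal torus of $H_K$. It follows that $T_\Omega$ is isomorphic
to a maximal torus of $H_\Omega$.

\step{Step 2:} Returning to $E$.

Let $N$ be the normalizer of a maximal torus of $H_E$. For any field
$F\supseteq E$, the $H(F)$-conjugacy classes of maximal tori of $H_F$ correspond
to the elements of the kernel of $H^1(F,N)\to H^1(F,H)$. By the bijections
recalled above, this kernel is the same for $F=E$ and for $F=\Omega$. Thus
$T_\Omega\cong T'_\Omega$ for some maximal torus $T'$ of $H_E$. The fields $E$
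and $\Omega$ have the same absolute Galois group, so the character groups of $T$
and $T'$ are isomorphic Galois modules. Therefore $T\cong T'$.
\end{proof}

\begin{remark}
Adjoining variables thus reduces the genus to the motivic genus, which for $E_8$
need not be a single element. Indeed, the algebra $D$ in the proof of
Theorem~\ref{th:E8} remains a division algebra over $k(x_1,\dots,x_n)$. So the
two groups constructed there remain distinct members of one genus over
$k(x,x_1,\dots,x_n)$, for every $n$.
\end{remark}

\end{document}
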